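\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,mathrsfs,stmaryrd}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ii}{{\rm i}}
\newcommand{\vv}{\mathsf{v}}
\newcommand{\Div}{\operatorname{Div}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tn}[1]{\llbracket #1\rrbracket}

\begin{document}

\title{\large\bf Global Trilinear Smooth Effects, Well-Posedness and Scattering\\
for Quadratic Derivative Nonlinear Schr\"odinger Equations\\
in the Plane with Small $L^2$ Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a global trilinear estimate for local averages of forced
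Schr\"odinger waves on $\R^2$. Using it, we show that quadratic derivative
Schr\"odinger equations and systems, with arbitrary masses and with
three-wave resonances, are globally well posed and scatter for small data
in the critical space $L^2(\R^2)$. The structural hypothesis is that the
symbols vanish to order greater than $1/2$ at the resonances whose group
velocities lie on a line. No spatial decay, symmetry or angular regularity
is assumed. The order $1/2$ cannot be lowered. For two classes of
equations we determine exactly which quadratic terms admit a smooth global
flow near zero.

\medskip
{\it MSC:} 35 Q 55, 35 P 25, 42 B 37.
\end{abstract}

\section{Introduction}

We study the system of derivative nonlinear Schr\"odinger equations
\begin{align}
\ii\partial_tu^j+a_j\Delta u^j=\sum_{k,l=1}^dB_{m^j_{kl}}(u^k,u^l)+C_j(u),
\quad u(0,x)=u_0(x), \label{sys}
\end{align}
where $u=(u^1,\dots,u^d):\R\times\R^2\to\mathbb C^d$,
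$a_j\in\R\setminus\{0\}$, the $C_j$ are homogeneous cubic polynomials, and
$$
B_m(f,g)(x)=(2\pi)^{-4}\iint e^{\ii x\cdot(\xi_1+\xi_2)}
m(\xi_1,\xi_2)\hat f(\xi_1)\hat g(\xi_2)\,d\xi_1d\xi_2 .
$$
The symbols have order one, so $L^2(\R^2)$ is the scaling critical space.
Complex conjugates are allowed, since $\bar u^j$ can be added as a
component with coefficient $-a_j$. A typical example, after the
substitution $u\mapsto|\nabla|u$, is the three-wave system
\begin{align}
\begin{aligned}
(\ii\partial_t+a_1\Delta)u^1&=\nabla u^3\wedge\nabla\bar u^2,\qquad
(\ii\partial_t+a_2\Delta)u^2=\nabla u^3\wedge\nabla\bar u^1,\\
(\ii\partial_t+a_3\Delta)u^3&=\nabla u^1\wedge\nabla u^2 .
\end{aligned}\label{3w}
\end{align}
Another one is the single equation
\begin{align}
\ii u_t+\Delta u=F(u,\bar u,Pu,P\bar u),\quad
P=\nabla\langle\nabla\rangle^{-b}, \label{scalar}
\end{align}
where $F$ is a homogeneous quadratic polynomial.

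Building on the smooth effects of Kenig, Ponce and Vega \cite{KPV}, Wang,
Han and Huang \cite{WHH} obtained global solutions and scattering for
general derivative nonlinearities with small data in the modulation spaces
$M^s_{2,1}(\R^n)$, which carry no spatial weight. Their nonlinearities are
at least cubic if $n\ge3$ and at least quartic if $n=2$, and they left the
quadratic case open. In the plane, cubic quasilinear equations with
non-localized data have since been treated by Ifrim and Tataru \cite{IT}
and by Ifrim, Pineau and Tataru \cite{IPT1}. The latter authors also
treated gravity water waves \cite{IPT2}, whose quadratic terms have no
nontrivial resonances.

For quadratic Schr\"odinger equations in the plane, global solutions with
\emph{weighted} data were constructed by Cohn \cite{Co}, Delort \cite{De},
Germain, Masmoudi and Shatah \cite{GMS}, and Ikeda, Katayama and Sunagawa
\cite{IKS}. These results rely on pointwise decay, and an $L^2$ solution
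has no rate of decay at all. Hirayama \cite{Hi} proved scattering in
$L^2(\R^2)$ for interactions without resonances. For resonant interactions
the nonlinear Loomis--Whitney inequality \cite{BCW,BHT} has led to results
which are local in time; see \cite{BHHT,HK,HKO}. Global results for
resonant problems without spatial weights are known in three or more
dimensions; see Ikeda, Kishimoto and Okamoto \cite{IKO}, Candy and Herr
\cite{CH} (with angular regularity), and Bejenaru, Borges and Chan
\cite{BBC}.

In this paper we treat resonant interactions in the plane, globally in
time, for arbitrary small $L^2$ data. The difficulty is the following.
Three resonant wave packets of diameter $\ell$ and $L^2$ norm $\delta$
have amplitude $\delta/\ell$ and overlap for a time $\ell$. Their
interaction has relative strength $\delta$ for \emph{every} large $\ell$.
Thus the estimates of \cite{BHHT,HK} lose a logarithm of the time, even at
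unit frequency, and smoothness of the data does not help.

Our starting point is Serre's compensated integrability \cite{Se}. We
apply it to the mass--momentum tensors of three waves, averaged at a scale
which depends on time and on the solution. For free particles the
resulting bound is the endpoint trilinear Kakeya inequality of Guth
\cite{Gu}; see also \cite{BCT}. The connection between Serre's argument
and Kakeya inequalities is known: see \cite{KBL}, which also describes
related work of Brazitikos and Carbery, and Lewko's endpoint restriction
theorem for free waves. What we need is an estimate for \emph{forced}
waves in which the forcing is controlled by the quantity being estimated.
In this respect it is a trilinear analogue of the bilinear Morawetz
estimates in \cite{PV,IT}.

\subsection{Resonances and the null condition}

To the term $B_m(u^k,u^l)$ in the equation for $u^j$ we attach the triple
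$(\alpha_1,\alpha_2,\alpha_3)=(a_k,a_l,-a_j)$. For $\xi_1+\xi_2+\xi_3=0$
let $\vv_i=2\alpha_i\xi_i$ be the group velocities, and put
\begin{gather*}
\Omega=\sum_{i=1}^3\alpha_i|\xi_i|^2,\qquad
W=(\vv_1-\vv_3)\wedge(\vv_2-\vv_3)=4\kappa\,\xi_1\wedge\xi_2,\\
\kappa=\alpha_1\alpha_2+\alpha_2\alpha_3+\alpha_3\alpha_1 .
\end{gather*}
The three waves are resonant if $\Omega=0$. Their velocities lie on a line
if $W=0$. Let $\xi_{\max}$ and $\xi_{\min}$ be the largest and the
smallest of the $|\xi_i|$. We say that $m$ satisfies the \emph{null
condition of order $\gamma$} if it is smooth where $\xi_{\min}>0$ and
\begin{align}
|m|\lesssim\xi_{\max}\Big(\frac{|\Omega|+|W|}{\xi_{\max}^2}\Big)^{\gamma},
\qquad|\nabla^km|\lesssim_k\xi_{\max}\,\xi_{\min}^{-k},\quad k\ge1.
\label{null}
\end{align}
The symbol need not vanish at resonances with $W\ne0$. These form a three
dimensional set when $\kappa<0$, so the quadratic terms cannot in general
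be removed by dividing by $\Omega$.

\subsection{Main Results}

We write $S(t)={\rm diag}(e^{\ii a_jt\Delta})$. The space $X$ is defined in
Section \ref{RES}.

\begin{thm}\label{main}
Let every $m^j_{kl}$ satisfy \eqref{null} for some $\gamma>1/2$. There is
$\delta>0$ such that for $\|u_0\|_{L^2(\R^2)}<\delta$ the system
\eqref{sys} has a global solution
$u\in C_b(\R,L^2)\cap L^4(\R^{1+2})$ of norm $\lesssim\|u_0\|_2$. The limits
$$
u_\pm=\lim_{t\to\pm\infty}S(-t)u(t)
$$
exist in $L^2$. The maps $u_0\mapsto u$ and $u_0\mapsto u_\pm$ are
analytic, and the scattering operator $u_-\mapsto u_+$ is an analytic
diffeomorphism between neighborhoods of zero in $L^2$. If in addition
$u_0\in H^k$, $k\in\mathbb N$, then $u\in C_b(\R,H^k)$ and the limits
exist in $H^k$.
\end{thm}

The solution is unique among those which, on each $[0,T]$, are
restrictions of elements of a fixed small ball of $X$, and similarly for
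negative times. For $L^2$ solutions the quadratic terms are defined by
summing their Littlewood--Paley pieces. This agrees with the usual meaning
for $H^1$ solutions. Since $M^s_{2,1}\subset L^2$ for $s\ge0$, the theorem
applies to small data in all these modulation spaces.

The next result shows that $1/2$ is the correct threshold. Notice that
\eqref{second} must hold, for the symmetrized symbols, whenever the map
$u_0\mapsto u\in L^\infty(\R,L^2)$ is $C^2$ at the origin of $L^2$.

\begin{thm}\label{sharp}
Let $m$ be locally bounded, and continuous where $\xi_{\min}>0$. Assume that
\begin{align}
\sup_{T>0}\Big\|\int_0^Te^{\ii\alpha_3t\Delta}
B_m(e^{\ii\alpha_1t\Delta}f_1,e^{\ii\alpha_2t\Delta}f_2)\,dt\Big\|_2
\lesssim\|f_1\|_2\|f_2\|_2 \label{second}
\end{align}
for all $\hat f_1,\hat f_2\in C_c^\infty$. Then $|m|\lesssim|W|^{1/2}$ on
$\{\Omega=0,\ W\neq0\}$.
\end{thm}

For the examples above the two theorems give complete answers.

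\begin{cor}\label{cor1}
Let $b>1/2$. If
\begin{align}
F=Pu\cdot G_1Pu+P\bar u\cdot G_2P\bar u+\bar u\,(e\cdot P\bar u)
+c\,Pu\wedge P\bar u \label{good}
\end{align}
with complex matrices $G_1,G_2$, $e\in\mathbb C^2$ and $c\in\mathbb C$,
then the conclusions of Theorem \ref{main} hold for \eqref{scalar}, with
real analytic maps. For every other homogeneous quadratic polynomial $F$
there is no solution map $L^2\to L^\infty(\R,L^2)$ which is $C^2$ at zero.
\end{cor}

\begin{cor}\label{cor2}
Consider the system
$$
\ii\partial_tu^j+a_j\Delta u^j=\sum_{k\le l}\nabla u^k\cdot G^j_{kl}\nabla u^l
$$
with complex matrices $G^j_{kl}$, where $G^j_{kk}$ is symmetric. Assume
$\kappa(\alpha_1+\alpha_2)(\alpha_2+\alpha_3)(\alpha_3+\alpha_1)\ne0$ for
each term which is present. If $G^j_{kl}$ is antisymmetric whenever
$\kappa<0$, then the system is globally well posed and scatters for small
data in the critical space $\dot H^1(\R^2)$. Otherwise there is no
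solution map $\dot H^1\to L^\infty(\R,\dot H^1)$ which is $C^2$ at zero.
\end{cor}

In particular, \eqref{3w} scatters for small $\dot H^1$ data if $a_j>0$,
$a_3\notin\{a_1,a_2\}$ and $1/a_3\ne1/a_1+1/a_2$. This includes the
resonant range $1/a_3<1/a_1+1/a_2$.

We do not treat the endpoint $\gamma=1/2$, nor non-elliptic operators, for
which the curvature used in \eqref{CH} is missing. Theorem \ref{sharp}
shows that \eqref{second} fails for $Pu\wedge P\bar u$ when $b<1/2$. It
also fails for the term $Q(u,u)$ of \cite{GMS}, whose symbol equals $1$ at
high frequencies. So that result for weighted data is not contained in ours.

\subsection{Notations}\label{NOT}

Implicit constants may depend on the system. We write
$\langle x\rangle=(1+|x|^2)^{1/2}$, and $\|\cdot\|_{\mathcal M}$ is the
total variation of a measure. The spectrum of a function is the support of
its spatial Fourier transform. For a cube $Q$, $CQ$ is its concentric
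dilate. We fix an even smooth $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$
and supported in $[-2,2]$. We put $\psi(s)=\chi(s)-\chi(2s)$,
$\tilde\psi(s)=\chi(s/2)-\chi(4s)$, and $P_N=\psi(|D|/N)$ for $N\in2^\Z$.
Finally, $w(z)=c\langle z\rangle^{-12}$ is a probability density on $\R^2$
and $w_\ell=\ell^{-2}w(\cdot/\ell)$.

For a given coefficient $\alpha$, let
$\mathscr AF(t)=\int_0^te^{\ii\alpha(t-\tau)\Delta}F(\tau)d\tau$. We use
the spaces $U^p$ and $V^2$ of right continuous $L^2$-valued functions
vanishing at $-\infty$. The norm $\|u\|_{V^2}$ is the $2$-variation of
$e^{-\ii\alpha t\Delta}u(t)$. The space $U^p$ is the atomic space with atoms
$\sum_k1_{I_k}(t)e^{\ii\alpha t\Delta}f_k$, where the intervals $I_k$ are
disjoint and $\sum\|f_k\|_2^p\le1$. We need the following facts from
\cite[Section 2]{HHK}.
\begin{itemize}
\item[(U1)] $U^2\subset V^2\subset U^4\subset L^\infty_tL^2_x\cap L^4_{t,x}$.
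\item[(U2)] If $F\in L^1_tL^2_x$ is supported in $t\ge0$, then
$$
\|\mathscr AF\|_{U^2}\lesssim\sup_{\|g\|_{V^2}\le1}\Big|\iint F\bar g\Big|,
\qquad
\|\mathscr AF\|_{V^2}\lesssim\sup_{\|g\|_{U^2}\le1}\Big|\iint F\bar g\Big|.
$$
\item[(U3)] For $n\ge1$, each $u\in V^2$ splits as $u'+u''$ with
$\|u'\|_{U^2}\lesssim n\|u\|_{V^2}$ and
$\|u''\|_{U^4}\lesssim2^{-n}\|u\|_{V^2}$.
\end{itemize}
We also use Tao's bilinear restriction theorem \cite{Ta} in the form
proved by Candy and Herr \cite[Theorem 1.1 and Lemma 2.1]{CH}. Let $u_1,u_2$
have coefficients $\alpha_1,\alpha_2$ and spectra in the balls
$B(\xi_j^0,c\varrho)$, where $\varrho=|\alpha_1\xi_1^0-\alpha_2\xi_2^0|>0$
and $c$ is small. Then
\begin{align}
\|u_1u_2\|_{L^{9/5}(\R^{1+2})}\lesssim
\varrho^{-2/9}\|u_1\|_{V^2}\|u_2\|_{V^2}. \label{CH}
\end{align}
A Galilean transformation and a dilation reduce this to the case
$\xi_1^0=0$, $\varrho=1$, which is covered there.

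In Section \ref{TRI} we prove the global trilinear estimate. In Section
\ref{BIL} we estimate the interactions away from resonance, and in Section
\ref{RES} the resonant ones. Theorem \ref{main} is proved in Section
\ref{PF1} and the other results in Section \ref{PF2}. The Appendix
contains the form of the Loomis--Whitney inequality that we use.

\section{Global trilinear smooth effects}\label{TRI}

In this section the variables are $(t,y)\in\R\times\R^2$, and
$\hat\beta=(1,\beta)$ for $\beta\in\R^2$. We fix $\beta_1,\beta_2,\beta_3$ with
\begin{align}
|\beta_j|\lesssim1,\qquad
|\det(\hat\beta_1,\hat\beta_2,\hat\beta_3)|\gtrsim1, \label{trans}
\end{align}
and a constant $c_0>0$ which is small in terms of these two bounds. A
\emph{tensor} is a field of symmetric positive semidefinite $3\times3$ matrices
$$
T=\begin{pmatrix}\rho&J^{\top}\\ J&\Sigma\end{pmatrix},\qquad
\Div T=(\partial_t\rho+\dv J,\ \partial_tJ+\dv\Sigma).
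$$
Serre's inequality \cite[Theorem 2.3]{Se} gives
\begin{align}
\int_{\R^3}(\det T)^{1/2}\lesssim\|\Div T\|_{\mathcal M}^{3/2} \label{serre}
\end{align}
for smooth compactly supported tensors. By truncation, mollification and
Fatou's lemma it holds for all integrable tensors.

\begin{lem}\label{L21}
If $T_1,T_2,T_3$ are integrable tensors with
$|J_j-\beta_j\rho_j|\le2c_0\rho_j$, then
$$
\int_{\R^3}(\rho_1\rho_2\rho_3)^{1/2}\lesssim
\prod_{j=1}^3\|\Div T_j\|_{\mathcal M}^{1/2}.
$$
\end{lem}
{\bf Proof.} By homogeneity it suffices to bound the left side when all
$\|\Div T_j\|_{\mathcal M}\le1$. Where $\rho_j>0$, positivity gives
$T_j\ge\rho_j(1,J_j/\rho_j)\otimes(1,J_j/\rho_j)$. Hence
$\det(T_1+T_2+T_3)\gtrsim\rho_1\rho_2\rho_3$, and we apply \eqref{serre}.
$\hfill\Box$

\medskip
Put $\sigma=2^{-9}$. A \emph{scale function with floor} $\ell_0=A_0^\sigma\ge1$
is a function
\begin{align}
\ell(t)=A(t)^\sigma,\qquad A(t)=\inf_{n\in\Z}(L_n+|t-n|)^{1/2}, \label{scale}
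\end{align}
where the $L_n\in[A_0^2,\infty]$ are not all infinite and
$\sum_nL_n^{-1/4}\le1$.

\begin{lem}\label{L22}
We have $|A'|\le1/(2A)$ and
$\int A^{-3}dt+\|A''\|_{\mathcal M}\lesssim A_0^{-1/2}$.
\end{lem}
{\bf Proof.} Locally the infimum is a minimum over finitely many $n$, which
gives the first bound. We have $A^{-3}\le\sum_n(L_n+|t-n|)^{-3/2}$ and
$\sum L_n^{-1/2}\le A_0^{-1/2}$. The function $A$ is concave between
consecutive integers, and $A'$ jumps upward at $n$ by at most $L_n^{-1/2}$.
This bounds the positive part of $A''$. Since $|A'|\le1/(2A_0)$, the mass
of the negative part exceeds that of the positive part by at most $1/A_0$.
$\hfill\Box$

\begin{prop}\label{kakeya}
Let $\ell(t)$ be a scale function with a sufficiently large floor $\ell_0$.
Let $T_1,T_2,T_3$ be tensors, locally absolutely continuous in $t$ with
values in $W^{3,1}(\R^2)$, such that
\begin{gather}
|J_j-\beta_j\rho_j|\le c_0\rho_j,\qquad{\rm tr}\,\Sigma_j\lesssim\rho_j,
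\label{cone}\\
\Div T_j=s_j+(0,\mathcal P_j(\nabla_y)\rho_j),\qquad
\sup_t\|\rho_j(t)\|_{L^1_y}+\|s_j\|_{L^1_{t,y}}\le M_j. \label{law}
\end{gather}
Here $\mathcal P_j$ is a vector of homogeneous cubic polynomials with
coefficients $O(\ell_0)$. Then
\begin{align}
\iint\prod_{j=1}^3\big(w_{\ell(t)}*\rho_j(t)\big)^{1/2}\,dy\,dt
\lesssim(M_1M_2M_3)^{1/2}. \label{kak}
\end{align}
\end{prop}
{\bf Proof.} For a cube $Q=I\times Y\subset\R\times\R^2$ of side $b$ put
$$
\mathfrak m_j(Q)=b^{-1}\int_{3Q}\rho_j+\int_{3Q}|s_j| .
$$
Let $\chi_Q\ge0$ be a cutoff adapted to $2Q$ and equal to $1$ on $Q$. We have
\begin{align}
\int_Y\rho_j(t)\,dy&\lesssim\mathfrak m_j(Q),&&t\in I, \label{slice1}\\
\mathfrak m_j(3Q)&\lesssim\int_{C_1Y}\rho_j(t)\,dy+\int_{C_1Q}|s_j|,&&t\in I,
\label{slice2}
\end{align}
for a fixed $C_1$. Both follow from the first component of \eqref{law} and
$|J_j|\lesssim\rho_j$. For \eqref{slice1} we test against $\chi_Q$, and for
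\eqref{slice2} we integrate over truncated cones with base at time $t$.

{\it Step 1: a local estimate.} Let $Q$, of side $b$, be tiled by cubes $q$
of side $a$, where $6a\le b\le a^2$ and $a\gtrsim\ell_0$. We claim that
\begin{align}
\sum_{q\subset Q}\prod_j\mathfrak m_j(q)^{1/2}\lesssim
\prod_j\mathfrak m_j(Q)^{1/2}. \label{local}
\end{align}
Take a smooth $\zeta\ge0$ supported in $[-3,3]^3$ with $\zeta\ge1$ on
$[-2,2]^3$. Put $\zeta_a=a^{-3}\zeta(\cdot/a)$ and
$$
\tilde T_j=\chi_Q\big(\zeta_a*T_j
+a(\zeta_a*|s_j|)\,\hat\beta_j\otimes\hat\beta_j\big).
$$
This tensor satisfies \eqref{cone}, and
$\tilde\rho_j\ge a^{-2}\mathfrak m_j(q)$ on $q$. In
$\|\Div\tilde T_j\|_{\mathcal M}$ the terms containing $s_j$ contribute
$O(\int_{3Q}|s_j|)$. The others contribute
$O\big((b^{-1}+\ell_0a^{-3})\int_{3Q}\rho_j\big)$, after moving
$\mathcal P_j$ onto $\zeta_a$. So
$\|\Div\tilde T_j\|_{\mathcal M}\lesssim\mathfrak m_j(Q)$, and Lemma
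\ref{L21} gives \eqref{local}.

Let now $b\gtrsim A_0$ be a power of two. We apply \eqref{local} nine
times, each time passing to the least power of two which is not smaller
than the square root of the previous side. Thus \eqref{local} also holds
for cubes $q$ of a side $\ell_b\sim b^\sigma$.

{\it Step 2: a global estimate.} Partition $\R$ into the maximal dyadic
intervals $I$ with $|I|\le\inf_IA$. Tile each $I\times\R^2$ by cubes of
side $|I|$, and let $\mathcal Q$ be the family of all these cubes. By Lemma
\ref{L22}, $A\sim|I|$ on $C_1I$. Hence the cubes $C_1Q$ have bounded
overlap, and $\sum_I|I|^{-2}\lesssim1$. We claim that
\begin{align}
\sum_{Q\in\mathcal Q}\prod_j\mathfrak m_j(3Q)^{1/2}
\lesssim(M_1M_2M_3)^{1/2}. \label{global}
\end{align}
We omit the index $j$. For $z\in\R^2$ we pass to an accelerated frame:
$$
T^z(t,y)=G\,T(t,y-A(t)z)\,G^{\top},\qquad
G=\begin{pmatrix}1&0\\A'(t)z&{\rm Id}\end{pmatrix}.
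$$
The entries of $T^z$ are $\rho$, $J+A'z\rho$ and
$\Sigma+A'(z\otimes J+J\otimes z)+A'^2\rho\,z\otimes z$. Differentiating,
we get
\begin{align}
\Div T^z=Gs+(0,\ \mathcal P(\nabla_y)\rho+A''z\rho), \label{acc}
\end{align}
where all functions on the right are evaluated at $(t,y-A(t)z)$.

Take $0\le\zeta\in C_c^\infty(\R^2)$ with $\zeta\ge1$ on $\{|z|\le2C_1\}$.
Let $\mathcal Q'\subset\mathcal Q$ be a finite family, contained in a slab
$\{|t|<\tau\}$, and put
$$
\tilde T=1_{\{|t|<\tau\}}\int T^z\zeta(z)\,dz
+\sum_{Q\in\mathcal Q'}|I|^{-2}\Big(\int_{C_1Q}|s|\Big)\chi_Q\,
\hat\beta\otimes\hat\beta .
$$
Since $A'$ is small, $|\tilde J-\beta\tilde\rho|\le2c_0\tilde\rho$. By
\eqref{slice2}, $\tilde\rho\gtrsim|I|^{-2}\mathfrak m(3Q)$ on
$Q\in\mathcal Q'$. The ends of the slab and the sum over $\mathcal Q'$
contribute $O(M)$ to the divergence. In \eqref{acc} we move
$\mathcal P$ onto $\zeta$, which produces the factor $A^{-3}$. Hence
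$$
\|\Div\tilde T\|_{\mathcal M}\lesssim
M\Big(1+\ell_0\int A^{-3}dt+\|A''\|_{\mathcal M}\Big)\lesssim M
$$
by Lemma \ref{L22}. Lemma \ref{L21} now gives \eqref{global}.

{\it Step 3: conclusion.} Let $Q=I\times Y\in\mathcal Q$, let
$a=\ell_{|I|}$, and let $q\subset Q$ be one of the cubes of side $a$. We
have $a\sim\ell(t)$ on $I$. By \eqref{slice1}, on $q$,
$$
w_{\ell(t)}*\rho_j(t)\lesssim a^{-2}\sum_{k\in\Z^2}
\langle k\rangle^{-12}\mathfrak m_j(q+(0,ak)).
$$
We apply Step 1 to spatial translates of the three tensors. It follows
that the left side of \eqref{kak} is bounded by a constant times
$$
\sum_{k_1,k_2,k_3\in\Z^2}\ \sum_{Q\in\mathcal Q}\ \prod_j
\langle k_j\rangle^{-6}\,\mathfrak m_j(Q+(0,ak_j))^{1/2}.
$$
If all $|k_j|\le|I|/a$, then
$\mathfrak m_j(Q+(0,ak_j))\lesssim\mathfrak m_j(3Q)$, and \eqref{global}
applies. For the other terms we fix $I$. The sum of
$\mathfrak m_j(Q+(0,ak_j))$ over the cubes above $I$ is $O(M_j)$, and the
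weights sum to $O((a/|I|)^4)=O(|I|^{-2})$. Summing over $I$ finishes the
proof. $\hfill\Box$

\section{Bilinear estimates with $\Omega$-decomposition}\label{BIL}

We fix one quadratic term of \eqref{sys}. We may assume $1/2<\gamma\le1$.
For $N_1,N_2,N_3,\varphi\in2^\Z$ we multiply its symbol by
$\tilde\psi(|\xi_1|/N_1)\tilde\psi(|\xi_2|/N_2)\psi(|\xi_3|/N_3)$ and by
one of the two functions
\begin{align}
\psi(W/\varphi)\chi(\Omega/\varphi),\qquad
\chi(2W/\varphi)\psi(\Omega/\varphi). \label{blocks}
\end{align}
We call the result a \emph{transversal block} in the first case and a
\emph{nonresonant block} in the second. The sum of the functions
\eqref{blocks} over all $\varphi$ telescopes to $1$ almost everywhere.

In this section and the next, $m$ denotes a nonzero block with
$\max N_j=1$. Thus $\varphi\lesssim1$. We put
$$
\lambda=\min N_j,\qquad K=K_0\max(1/\lambda,1/\varphi),
$$
where $K_0$ is a large constant. Then $|m|\lesssim\varphi^\gamma$ and
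$|\nabla^km|\lesssim K^k$. For a transversal block we have $\kappa\ne0$ and
$\varphi\lesssim\lambda$, so $K\sim1/\varphi$.

The norms of $u_j$ always refer to the coefficient $\alpha_j$. The
operator $\mathscr A$ applied to $B_m(u_1,u_2)$ has coefficient
$-\alpha_3$. We write $\mathscr A_TF=\mathscr A(1_{[0,T)}F)$, and all
estimates are uniform in $T<\infty$. Put
$$
\mathcal L_m(f_1,f_2,f_3)=\int B_m(f_1,f_2)f_3\,dx
=\int B^{ij}_m(f_i,f_j)f_k\,dx,\quad\{i,j,k\}=\{1,2,3\}.
$$
The second equality defines $B^{ij}_m$.

For a transversal block and dyadic $\mu\lesssim\varphi$ let
$m_\mu=m\,\psi(\Omega/\mu)$. For a nonresonant block let $\mu=\varphi$ and
$m_\mu=m$. In both cases put
$$
h=1/\mu,\qquad\tilde m=\frac{m_\mu}{1-e^{-\ii h\Omega}},\qquad
u_j^h(t)=e^{\ii\alpha_jh\Delta}u_j(t-h).
$$
We have $1/2\le|h\Omega|\le2$ on the support, so
$|\tilde m|\lesssim\varphi^\gamma$ and
$\|\tilde m\|_{H^3(\R^4)}\lesssim(K/\mu)^3$. Therefore
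\begin{align}
\begin{gathered}
B^{ij}_{\tilde m}(f,g)(x)=\iint\mathcal K(y,y')f(x-y)g(x-y')\,dy\,dy',\\
\|\mathcal K\|_{L^1}\lesssim(K/\mu)^3.
\end{gathered}\label{kernel}
\end{align}
The following lemma is a finite difference version of the usual argument
with high modulations.

\begin{lem}\label{L31}
Let $\theta:\R\to[0,1]$ satisfy
$\|\theta-\theta(\cdot-h)\|_{L^2}^2\lesssim h$, and let
$H=\supp\theta\cup(h+\supp\theta)$. If $\|u_j\|_{V^2}\le1$ and $u_3$ has
compact support in time, then
$$
\Big|\int\theta(t)\mathcal L_{m_\mu}(u_1,u_2,u_3)\,dt\Big|\lesssim
\mu^{-1/2}\max\|B^{ij}_{\tilde m}(u_i^*,u_j^*)\|_{L^2(H\times\R^2)} .
$$
The maximum is over $i\ne j$ and over all choices $u_k^*\in\{u_k,u_k^h\}$.
\end{lem}
{\bf Proof.} Since $m_\mu=\tilde m-\tilde me^{-\ii h\Omega}$, the integral equals
$$
\int\big[\theta(t)\mathcal L_{\tilde m}(u_1,u_2,u_3)
-\theta(t-h)\mathcal L_{\tilde m}(u_1^h,u_2^h,u_3^h)\big]dt .
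$$
We write the bracket as a telescoping sum of four terms. Three of them
contain a factor $u_k-u_k^h$. Summing along progressions of step $h$ shows
that $\|u_k-u_k^h\|_{L^2_{t,x}}^2\le h\|u_k\|_{V^2}^2$. The fourth contains
$(\theta-\theta(\cdot-h))u_3^h$, whose $L^2_{t,x}$ norm is also
$O(h^{1/2})$. The Cauchy--Schwarz inequality concludes the proof.
$\hfill\Box$

\begin{lem}\label{L32}
With $\eta=(\mu/\varphi)^{1/2}$ we have
\begin{align}
\|B^{ij}_{\tilde m}(u_i,u_j)\|_{L^2(\R^{1+2})}\lesssim
\varphi^\gamma\eta\,\log^2(K/\mu)\,\|u_i\|_{V^2}\|u_j\|_{V^2}. \label{bil}
\end{align}
If the block is nonresonant and $\varphi\ge C_2\lambda$, with $C_2$ large,
then $\varphi\sim1$ and one can take $\eta=\lambda^{1/2}$.
\end{lem}
{\bf Proof.} We first prove \eqref{bil} without the logarithm for free
waves with data $f_i,f_j$. By Plancherel's identity, the square of the left
side is bounded by a constant times
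\begin{align}
\varphi^{2\gamma}\iint\Big(\int_{\supp\tilde m}\delta(\Omega-\tau)
|\hat f_i(\xi_i)\hat f_j(\xi_j)|\,d\xi_i\Big)^2d\xi_k\,d\tau. \label{pl}
\end{align}
For a transversal block $|\tau|\le2\mu$, and Proposition \ref{LW} gives the
claim. For a nonresonant block $\eta=1$. We drop the restriction to
$\supp\tilde m$ and use the $L^4$ Strichartz estimate for the data
$\mathscr F^{-1}|\hat f_i|$ and $\mathscr F^{-1}|\hat f_j|$.

Let the block be nonresonant with $\varphi\ge C_2\lambda$, so that
$\lambda$ is small. By symmetry let $N_3=\lambda$. Then
\begin{align}
\Omega=(\alpha_1+\alpha_2)|\xi_1|^2+2\alpha_2\xi_1\cdot\xi_3
+(\alpha_2+\alpha_3)|\xi_3|^2. \label{Om}
\end{align}
As $|\Omega|\sim\varphi\gg\lambda$, we have $\alpha_1+\alpha_2\ne0$. Hence
$\varphi\sim1$ and $|\vv_i-\vv_j|\gtrsim1$ for all pairs. We may assume that
one of $\hat f_i,\hat f_j$ is supported in a ball of radius $O(\lambda)$.
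This is clear if $3\in\{i,j\}$. Otherwise we split both functions into
squares of side $\lambda$, note that each square interacts with $O(1)$
others, and sum by the Cauchy--Schwarz inequality. The inner integral in
\eqref{pl} is then over an arc of a circle or of a line of length
$O(\lambda)$, on which the gradient $\vv_i-\vv_j$ of $\Omega$ is bounded
below. The measure has mass $O(\lambda)$, and the Cauchy--Schwarz
inequality gives $\eta=\lambda^{1/2}$.

Summing squares over pairs of intervals extends these bounds to
$U^2\times U^2$. By \eqref{kernel} and (U1), the norm on $U^4\times U^4$ is
$O((K/\mu)^3)$. Now \eqref{bil} follows from (U3) with $n=C\log(K/\mu)$.
$\hfill\Box$

\medskip
For a nonresonant block, $K\sim1/\varphi$ if $\varphi<C_2\lambda$, and
$K\sim1/\lambda$ otherwise. Thus (U2), Lemma \ref{L31} with $\theta=1$, and
Lemma \ref{L32} give the following.

\begin{cor}\label{C33}
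For a nonresonant block,
$$
\|\mathscr A_TB_m(u_1,u_2)\|_{U^2}\lesssim
K^{1/2-\gamma}\log^2K\,\|u_1\|_{V^2}\|u_2\|_{V^2}.
$$
\end{cor}

For a transversal block the same argument gives no decay as $\mu\to0$. We
therefore remove a neighborhood of the resonant set whose width depends on
time. Put
$$
\Psi_\ell(s)=1-\sum_{\mu\in2^\Z}(1-\chi(\mu\ell))\psi(s/\mu).
$$
This function is supported in $|s|\le4/\ell$, equals $1$ for
$|s|\le1/(2\ell)$, and satisfies $|\Psi_\ell^{(k)}|\lesssim\ell^k$. Given a
scale function, we split $B_m(u_1,u_2)=F^{\rm res}+F^{\rm nr}$, where
\begin{align}
F^{\rm res}(t)=B_{m\Psi_{\ell(t)}(\Omega)}(u_1(t),u_2(t)). \label{split}
\end{align}

\begin{prop}\label{P34}
Let $m$ be a transversal block and $\ell_0\ge K$. Let
$\|u_1\|_{V^2},\|u_2\|_{V^2}\le1$, with spectra in $\{|\xi|\le2\}$. There is
a scale function with floor $\ell_0$ such that
$$
\|\mathscr A_TF^{\rm nr}\|_{U^2}\lesssim\varphi^{\gamma-1/2}\log^3\ell_0 .
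$$
\end{prop}
{\bf Proof.} We may assume $u_1\ne0$. Put
$$
e_n=\sup_{|t-n|\le1}\big(\|u_1(t)\|_\infty+\|u_2(t)\|_\infty\big).
$$
Then $\sum_ne_n^4\lesssim1$. For free waves this follows from the $L^4$
Strichartz estimate, because their space-time spectrum is bounded. It
extends to $U^4$ atoms by summation, and to $V^2$ by (U1). We define
$\ell(t)$ by \eqref{scale} with $L_n=A_0^2+(C/e_n)^{16}$ and $C$ large.

We have $F^{\rm nr}=\sum_\mu\theta_\mu B_{m_\mu}(u_1,u_2)$ with
$\theta_\mu(t)=1-\chi(\mu\ell(t))$. On the support of $\theta_\mu'$ we have
$|\theta_\mu'|\lesssim A^{-2}$ and $h\sim\ell\le A$. Hence
$$
\|\theta_\mu-\theta_\mu(\cdot-h)\|_2^2\le h^2\|\theta_\mu'\|_2^2
\lesssim h\int A^{-3}dt\lesssim h,
$$
and Lemma \ref{L31} applies. Together with (U2) and Lemma \ref{L32}, it gives
\begin{align}
\|\mathscr A_T(\theta_\mu B_{m_\mu}(u_1,u_2))\|_{U^2}\lesssim
\varphi^{\gamma-1/2}\log^2(K/\mu). \label{mu1}
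\end{align}

We improve this for $\mu\le\ell_0^{-2}$. We may assume that the test
function $u_3$ has bounded spectrum, so that $u_3$ and $u_3^h$ are bounded.
If $t\in\supp\theta_\mu$, then $A(t)\ge\mu^{-1/\sigma}$. For
$|n-t|\le2h+1$ this forces $L_n-A_0^2\gtrsim\mu^{-2/\sigma}$, that is,
$e_n\lesssim\mu^{64}$. At bounded frequencies the kernel of
$e^{\ii\alpha h\Delta}$ has $L^1$ norm $O(h^2)$. So
$|u_1^*|+|u_2^*|\lesssim\mu^{62}$ on $H\times\R^2$. Every pair $\{i,j\}$
contains $1$ or $2$, and \eqref{kernel} gives
$$
\|B^{ij}_{\tilde m}(u_i^*,u_j^*)\|_{L^\infty(H\times\R^2)}\lesssim K^3\mu^{59}.
$$
On $\supp m$ we have $|\vv_i-\vv_j|\gtrsim|W|\gtrsim1/K$. We decompose the
two spectra into balls of radius $c/K$. Applying \eqref{kernel} and
\eqref{CH} to the pairs of balls which meet $\supp m$, we get
$$
\|B^{ij}_{\tilde m}(u_i^*,u_j^*)\|_{L^{9/5}(\R^{1+2})}\lesssim K^C\mu^{-3}.
$$
Since $\|f\|_2\le\|f\|_{9/5}^{9/10}\|f\|_\infty^{1/10}$, the
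$L^2(H\times\R^2)$ norm is $O(K^C\mu^3)$. By Lemma \ref{L31}, the left side
of \eqref{mu1} is $O(K^C\mu^2)$.

We use this bound for $\mu\le\ell_0^{-C'}$ with $C'$ large. These terms sum
to $O(1/K)$. For the other $O(\log\ell_0)$ values of $\mu$ we use
\eqref{mu1}. $\hfill\Box$

\section{Estimates with resonant interaction}\label{RES}

We first define the working space. Fix a Schwartz function $\Phi\ge0$ with
$\int\Phi=1$ and spectrum in the unit ball, and let
$\Phi_r=r^{-2}\Phi(\cdot/r)$. For $f,g\in L^2(\R^2)$ put
\begin{align}
[g,f]_r=\sup_{\mathbf p,\mathbf q}\sum_k
\Big\|\Phi_r*\big(p_k(D)g\cdot\overline{q_k(D)f}\big)\Big\|_{L^1}. \label{pair}
\end{align}
The supremum is over smooth vector-valued symbols $\mathbf p=(p_k)$ and
$\mathbf q=(q_k)$, with finitely many components, such that
$|\nabla^i\mathbf p|,|\nabla^i\mathbf q|\le r^i$ for $0\le i\le6$, in the
Euclidean norm. The expression \eqref{pair} is a seminorm in each
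variable, and
\begin{align}
\Big|\int g\bar f\Big|\le[g,f]_r=[\bar g,\bar f]_r\le\|g\|_2\|f\|_2 .
\label{pair2}
\end{align}
Let $v=\mathscr AF$, where $F\in L^1_tL^2_x$ is supported in a bounded part
of $\{t\ge0\}$. We put
$$
\tn{v}_r=\Big(\|v\|_{V^2}^2+\int[F(t),v(t)]_r\,dt\Big)^{1/2}<\infty .
$$
The integral measures the mass and momentum which $F$ transfers to $v$, as
seen at the spatial resolution $r$. The quantity $\tn{v}_r$ is homogeneous
but need not be subadditive, so we use it to define atoms. Let
$\varepsilon=(\gamma-1/2)/20$. For $N\in2^\Z$ and $R\ge1$ put
\begin{align*}
\|u\|_{Y(N,R)}&=\inf\Big\{\|u'\|_{U^2}+\sum_nR_n^\varepsilon\tn{v_n}_{R_n/N}:
\ u=u'+\sum_nv_n,\ R_n\ge R\Big\},\\
\|u\|_{X(N)}&=\sup_{R\ge1}R^{-2\varepsilon}\|u\|_{Y(N,R)},\qquad
\|u\|_X=\Big(\sum_N\|P_Nu\|_{X(N)}^2\Big)^{1/2}.
\end{align*}
The spaces $Y(N,R)$ are atomic spaces embedded in $V^2$. So they are
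complete, and so are $X(N)$ and $X\subset L^\infty_tL^2_x$. We have
$U^2\subset X(N)\subset V^2$. By (U1) and the Littlewood--Paley inequality,
\begin{align}
\|u\|_{V^2}+\|u\|_{L^4_{t,x}}\lesssim\|u\|_X. \label{emb}
\end{align}

In the rest of this section $m$ is a transversal block.

\begin{lem}\label{L41}
Let $c>0$ be small, and let $K_0$ be large in terms of $c$. There are a
finite set of indices $\nu$, smooth functions
$\chi_{j\nu},p_{j\nu},\tilde p_{j\nu}:\R^2\to[0,1]$, vectors $\beta_{j\nu}$,
and symmetric matrices $E_\nu$ with eigenvalues $1$ and $\varphi$, with the
following properties.
\begin{itemize}
\item[\rm(i)] $\sum_\nu\prod_j\chi_{j\nu}(\xi_j)=1$ on
$Z=\supp m\cap\{|\Omega|\le K^{-2}\}$.
\item[\rm(ii)] $p_{j\nu}=1$ on the $K^{-3}$-neighborhood of
$\supp\chi_{j\nu}$, and $\tilde p_{j\nu}=1$ on $\supp p_{j\nu}$. The
derivatives of order $k$ of these functions are $O(K^{2k})$. For each $j$
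the supports of the $\tilde p_{j\nu}$ have bounded overlap.
\item[\rm(iii)] $\beta_{1\nu},\beta_{2\nu},\beta_{3\nu}$ satisfy
\eqref{trans}, and $|2\alpha_jE_\nu^{-1}\xi-\beta_{j\nu}|\lesssim c$ on
$\supp\tilde p_{j\nu}$.
\end{itemize}
Only the bound for the overlap depends on $c$.
\end{lem}
{\bf Proof.} We claim that on $Z$ the angles between the $\xi_j$ are within
$O(\varphi)$ of multiples of $\pi/2$. If $\lambda\gtrsim1$, this follows
from $|\xi_i\wedge\xi_j|\sim\varphi$. Suppose that $\lambda$ is small, say
$N_3=\lambda$. Since $|\Omega|\le\lambda^2$, \eqref{Om} forces
$\alpha_1+\alpha_2=0$ and $|\xi_1\cdot\xi_3|\lesssim\lambda^2$. Thus $\xi_1$
and $\xi_3$ are orthogonal up to an angle $O(\lambda)$, and
$\varphi\sim\lambda$. The claim follows.

Cover the annulus $|\xi|\sim N_j$ by polar sectors of radial length $cN_j$
and angle $c\varphi$. Take a smooth partition of unity adapted to their
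doubles. Let $\nu$ run over the triples of functions from the three
partitions whose product is not identically zero on $Z$. This defines
$\chi_{j\nu}$ and gives (i). By the claim, each sector occurs in $O_c(1)$
triples. Let $p_{j\nu}$ and $\tilde p_{j\nu}$ be cutoffs adapted to fixed
dilates of the sectors. Both sides of a sector are at least $K^{-2}$, so
(ii) holds.

For each $\nu$ choose a point $(\xi_j^\nu)\in Z$ with
$\xi^\nu_j\in\supp\chi_{j\nu}$. Let $e$ be the direction of the longest
$\xi_j^\nu$. Put $E_\nu e=e$, $E_\nu e^\perp=\varphi e^\perp$ and
$\beta_{j\nu}=2\alpha_jE_\nu^{-1}\xi_j^\nu$. Since
$|\xi_j^\nu\cdot e^\perp|\lesssim\varphi$, these vectors are bounded. The
determinant in \eqref{trans} equals $W/\varphi$. Finally, each point of
$\supp\tilde p_{j\nu}$ has the form $(1+O(c))\xi_j^\nu+O(c\varphi)$, with a
scalar first factor. This proves (iii). $\hfill\Box$

\medskip
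We use the anisotropic local norms
$$
|f|_{\ell,\nu}(x)=\Big(\int|f(x-\ell E_\nu z)|^2w(z)\,dz\Big)^{1/2}.
$$
Let $q$ be a scalar or vector-valued symbol with
$|(E_\nu^{-1}\nabla)^iq|\le\eta\ell^i$ for $0\le i\le6$. By the Leibniz rule
and duality,
\begin{align}
\|\langle(\ell E_\nu)^{-1}(x-x_0)\rangle^{\pm6}q(D)f\|_2\lesssim
\eta\,\|\langle(\ell E_\nu)^{-1}(x-x_0)\rangle^{\pm6}f\|_2 \label{weight}
\end{align}
for all $x_0$. In particular $|q(D)f|_{\ell,\nu}\lesssim\eta|f|_{\ell,\nu}$.
Denote
$$
\mathcal I_\ell(f_1,f_2,f_3)=\sum_\nu\int_{\R^2}\prod_{j=1}^3
|p_{j\nu}(D)f_j|_{\ell,\nu}\,dx .
$$

\begin{prop}\label{P42}
For every scale function with floor $\ell_0\ge K^9$,
\begin{align}
\int_\R\mathcal I_{\ell(t)}(u_1(t),u_2(t),u_3(t))\,dt\lesssim
\varphi^{-1/2}\prod_{j=1}^3\|u_j\|_{Y(N_j,K^3)}. \label{I}
\end{align}
\end{prop}
{\bf Proof.} The left side is sublinear in each $u_j$. So we may assume
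that each $u_j$ is of one of two kinds. Either it is a $U^2$ atom, and we
put $r_j=K^3$. Or $u_j=\mathscr AF_j$ with $\tn{u_j}_{r_j}=1$, where
$r_j=R_j/N_j$ and $R_j\ge K^3$. Let $r=\max r_j$.

{\it Case 1: $\ell_0\ge r^3$.} We show that the left side of \eqref{I} is
$O(\varphi^{-1/2})$. We replace an atom
$\sum_k1_{I_k}e^{\ii\alpha_jt\Delta}f_k$ by the vector-valued free wave
$(e^{\ii\alpha_jt\Delta}f_k)_k$, with $F_j=0$. This can only increase
$\mathcal I$. In that case the quadratic expressions below are summed over $k$.

Fix $\nu$ and $j$, and put
$$
E=E_\nu,\quad U=p_{j\nu}(D)u_j,\quad G=p_{j\nu}(D)F_j,\quad
\mathcal V=-2\ii\alpha_jE^{-1}\nabla_x .
$$
Let $\omega$ be the convolution of $\Phi_{r_j}$ with the image of the
measure $w(z)dz$ under $z\mapsto K^4Ez$. We define a tensor $T_{j\nu}$, as a
function of $t$ and $y=E^{-1}x$, by
$$
\rho=\omega*|U|^2,\quad J=\omega*\re(\bar U\,\mathcal VU),\quad
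\Sigma=\omega*\re(\mathcal VU\otimes\overline{\mathcal VU}).
$$
The mass and momentum identities for
$\partial_tU=\ii\alpha_j\Delta_xU+G$ read
\begin{align*}
\partial_t\rho+\dv_yJ&=2\,\omega*\re(G\bar U),\\
\partial_tJ+\dv_y\Sigma&=\omega*\re(G\,\overline{\mathcal VU}+\bar U\,\mathcal VG)
+\alpha_j^2E^{-1}\nabla_x\Delta_x\rho .
\end{align*}
Since $\nabla_x=E^{-1}\nabla_y$, the last term is
$\mathcal P(\nabla_y)\rho$ with coefficients $O(K^4)$.

We apply \eqref{weight} with $\ell=K^4$ to the symbol
$(2\alpha_jE^{-1}\xi-\beta_{j\nu})\tilde p_{j\nu}$. By Lemma \ref{L41} we may
take $\eta=O(c)$, and so
$\omega*|\mathcal VU-\beta_{j\nu}U|^2\lesssim c^2\rho$. We now fix $c$ so
small that this implies \eqref{cone}, and then we fix $K_0$.

Let $M_{j\nu}$ be the least constant in \eqref{law}. Up to a constant
factor, the families $(p_{j\nu})_\nu$ and
$((E_\nu^{-1}\xi)_i\,p_{j\nu})_\nu$, $i=1,2$, are admissible in
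\eqref{pair} with $r=r_j$. Since $dx=\varphi\,dy$, the sources satisfy
$$
\varphi\sum_\nu\|s_{j\nu}\|_{L^1_{t,y}}\lesssim\int[F_j,u_j]_{r_j}dt\le1 .
$$
The mass of a free wave is constant. A wave of the second kind vanishes at
$t=0$, so its mass is bounded by its source. Hence
$\sum_\nu M_{j\nu}\lesssim\varphi^{-1}$.

In the variable $y$, a fixed fraction of the mass of $\omega$ lies within
distance $O(K^4+Kr)$ of the origin, and $K^4+Kr\lesssim\ell_0$. Therefore
$|U|^2_{\ell(t),\nu}\lesssim w_{\ell(t)}*_y\rho$. By Proposition
\ref{kakeya} and H\"older's inequality, the left side of \eqref{I} is at most
$$
C\varphi\sum_\nu(M_{1\nu}M_{2\nu}M_{3\nu})^{1/2}\lesssim\varphi^{-1/2}.
$$

{\it Case 2: $\ell_0<r^3$.} Then $r=R_j/N_j\le R_j^2$ for some $u_j$ of the
second kind. So it suffices to prove the bound $\varphi^{-1/2}\log^3r$. Let
$A_1=r^{3/\sigma}$. Replacing $L_n$ by $L_n+A_1^2$ gives a scale function
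with floor $r^3$. It is comparable to $\ell(t)$ on $\{A\ge A_1\}$, so Case 1
bounds the integral over this set.

The set $\{A<A_1\}$ has measure $O(A_1^3)$ by Lemma \ref{L22}. On it we
split $u_j=u_j'+u_j''$ by (U3), with $2^n\sim A_1^3$. Case 1 applies to
three $U^2$ atoms, since $\ell_0\ge K^9$. Thus $(u_1',u_2',u_3')$
contributes $O(n^3\varphi^{-1/2})$. By Bernstein's inequality and the
bounded overlap, $\mathcal I_\ell(f_1,f_2,f_3)\lesssim\prod\|f_j\|_2$. So the
other terms contribute $O(A_1^32^{-n})=O(1)$. $\hfill\Box$

\medskip
The next estimate says that a resonant product is controlled by the
product of the local norms, with no loss in $\ell$ or $\varphi$.

\begin{prop}\label{P43}
Let $r\ge K^3$, $\ell\ge r^3$ and $g=B_{m\Psi_\ell(\Omega)}(f_1,f_2)$. Then
$$
[g,\bar f_3]_r\lesssim\varphi^\gamma\,\mathcal I_\ell(f_1,f_2,f_3).
$$
\end{prop}
{\bf Proof.} By Lemma \ref{L41}, $g=\sum_\nu g_\nu$, where
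$$
g_\nu=B_{m_\nu}(f_{1\nu},f_{2\nu}),\quad
m_\nu=m\Psi_\ell(\Omega)\prod_j\chi_{j\nu}(\xi_j),\quad
f_{j\nu}=p_{j\nu}(D)f_j .
$$
The spectrum of $g_\nu$ lies in $-\supp\chi_{3\nu}$, and that of $\Phi_r$
in $\{|\xi|\le K^{-3}\}$. Hence
$[g,\bar f_3]_r\le\sum_\nu[g_\nu,\bar f_{3\nu}]_r$.

Fix $\nu$ and let $E=E_\nu$. Tile $\R^2$ by the rectangles
$Q=\ell E(n+[0,1)^2)$, $n\in\Z^2$. They have centers $x_Q$ and area
$|Q|=\varphi\ell^2$. Let $d(x,x')=\langle(\ell E)^{-1}(x-x')\rangle$.

On $\supp m_\nu$ we have
$E^{-1}\nabla_{\xi_j}\Omega=E^{-1}(\vv_j-\vv_3)=O(1)$ for $j=1,2$. Since also
$\ell\ge K^9$, all the derivatives
$$
((\ell E)^{-1}\nabla_{\xi_1})^i((\ell E)^{-1}\nabla_{\xi_2})^km_\nu
$$
are $O_{i,k}(\varphi^\gamma)$. They are supported where $|W|\sim\varphi$ and
$|\Omega|\le4/\ell$. By Proposition \ref{LW}, each of them defines a
trilinear form on $(L^2)^3$ of norm
$$
O(\varphi^\gamma\ell^{-1}\varphi^{-1/2})=O(\varphi^\gamma|Q|^{-1/2}).
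$$
Differentiating the symbol in this way multiplies the kernel of
$\mathcal L_{m_\nu}$ by monomials in $(\ell E)^{-1}(x_j-x_3)$, $j=1,2$. For
$x_j\in Q_j$ and $x_3\in Q$ we write
$$
x_{Q_j}-x_Q=(x_{Q_j}-x_j)+(x_j-x_3)+(x_3-x_Q).
$$
After applying $(\ell E)^{-1}$, the first and last terms are bounded
functions of one variable. Expanding powers of this identity, we obtain
$$
\|B_{m_\nu}(1_{Q_1}f_{1\nu},1_{Q_2}f_{2\nu})\|_{L^2(Q)}\lesssim
\frac{\varphi^\gamma}{|Q|^{1/2}}\prod_{j=1,2}
\frac{\|f_{j\nu}\|_{L^2(Q_j)}}{d(x_{Q_j},x_Q)^9}.
$$
Moreover $\|f\|_{L^2(Q_j)}\lesssim
d(x_{Q_j},x_Q)^6|Q|^{1/2}|f|_{\ell,\nu}(x_Q)$. Summing over $Q_1$ and $Q_2$ gives
\begin{align}
\|g_\nu\|_{L^2(Q)}\lesssim\varphi^\gamma|Q|^{1/2}\,
|f_{1\nu}|_{\ell,\nu}(x_Q)\,|f_{2\nu}|_{\ell,\nu}(x_Q). \label{gQ}
\end{align}

Let $\mathbf p,\mathbf q$ be as in \eqref{pair}. Since $Kr\le\ell$, they
satisfy \eqref{weight} with $\eta\lesssim1$. We drop $\Phi_r$ and write
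$g_\nu=\sum_Q1_Qg_\nu$. Then the sum in \eqref{pair} for
$(g_\nu,\bar f_{3\nu})$ is at most
\begin{align*}
&\sum_Q\|d(x,x_Q)^6\mathbf p(D)(1_Qg_\nu)\|_2\,
\|d(x,x_Q)^{-6}\mathbf q(D)\bar f_{3\nu}\|_2\\
&\qquad\lesssim\sum_Q\|g_\nu\|_{L^2(Q)}\,|Q|^{1/2}\,|f_{3\nu}|_{\ell,\nu}(x_Q).
\end{align*}
We insert \eqref{gQ} and note that $|f|_{\ell,\nu}\sim|f|_{\ell,\nu}(x_Q)$ on
$Q$. Summing over $\nu$ gives the result. $\hfill\Box$

\section{Proof of Theorem \ref{main}}\label{PF1}

We first explain how the estimates fit together. Everything except
$F^{\rm res}$ has a Duhamel integral in $U^2$. For
$v=\mathscr A_TF^{\rm res}$ we have to bound the source
$\int[F^{\rm res},v]_rdt$. By Proposition \ref{P43} it is controlled by the
trilinear functional of $(u_1,u_2,\bar v)$. By Proposition \ref{P42} this
functional is controlled by $\tn{v}_r$, which contains only the square root
of the source. So the inequality closes. The losses in $K$ are small
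powers, and the factor $\varphi^{\gamma-1/2}$ absorbs them.

\begin{prop}\label{P51}
Let $m$ be a block with $\max N_j=1$, and let $u_1,u_2$ have spectra in
$\{|\xi|\le2\}$. Then
$$
\|\mathscr A_TB_m(u_1,u_2)\|_{X(N_3)}\lesssim
K^{-2\varepsilon}\|u_1\|_{X(N_1)}\|u_2\|_{X(N_2)} .
$$
\end{prop}
{\bf Proof.} For a nonresonant block this follows from Corollary \ref{C33}.
Let $m$ be transversal, so that
$\varphi^{\gamma-1/2}\sim K^{-20\varepsilon}$. Let $\|u_j\|_{X(N_j)}=1$ for
$j=1,2$. Then $\|u_j\|_{Y(N_j,K^3)}\le K^{6\varepsilon}$.

Given $R\ge1$, put
$$
R'=\max(R,K^3),\qquad r=R'/N_3,\qquad\ell_0=r^3 .
$$
We take the scale function from Proposition \ref{P34} and use the splitting
\eqref{split}. Since $\ell_0\le R'^4$,
\begin{align}
\|\mathscr A_TF^{\rm nr}\|_{U^2}\lesssim K^{-20\varepsilon}\log^3R'. \label{a1}
\end{align}
By Propositions \ref{P43} and \ref{P42}, for every $u_3$,
\begin{align}
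\int_0^T[F^{\rm res}(t),\bar u_3(t)]_r\,dt\lesssim
K^{-8\varepsilon}\|u_3\|_{Y(N_3,K^3)}. \label{a2}
\end{align}
Let $v=\mathscr A_TF^{\rm res}$. Taking $u_3\in U^2$ in \eqref{a2}, and using
\eqref{pair2} and (U2), we get $\|v\|_{V^2}\lesssim K^{-8\varepsilon}$. Next
we take $u_3=\bar v$. It has coefficient $\alpha_3$, and
$\|\bar v\|_{Y(N_3,K^3)}\le R'^\varepsilon\tn{v}_r$. Hence
$$
\tn{v}_r^2\lesssim K^{-16\varepsilon}+K^{-8\varepsilon}R'^\varepsilon\tn{v}_r .
$$
Since $T<\infty$, $\tn{v}_r$ is finite. Therefore
$\tn{v}_r\lesssim K^{-8\varepsilon}R'^\varepsilon$. Together with \eqref{a1},
this gives
$$
\|\mathscr A_TB_m(u_1,u_2)\|_{Y(N_3,R)}\lesssim
K^{-8\varepsilon}R'^{2\varepsilon}\le K^{-2\varepsilon}R^{2\varepsilon}.
$$
As $R$ is arbitrary, the proof is complete. $\hfill\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{main}.} Now $m$ denotes again a full
symbol. The map $u\mapsto N^{-1}u(t/N^2,x/N)$ is an isometry from $X(M)$
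onto $X(M/N)$. It replaces $m$ by $N^{-1}m(N\,\cdot)$, which satisfies
\eqref{null} with the same constants. So Proposition \ref{P51} applies to
all blocks after scaling. Summing over $\varphi$, we obtain
$$
\|P_{N_3}\mathscr A_TB_m(P_{N_1}u_1,P_{N_2}u_2)\|_{X(N_3)}\lesssim
\Big(\frac{\min N_j}{\max N_j}\Big)^{\varepsilon}
\prod_{j=1,2}\|P_{N_j}u_j\|_{X(N_j)} .
$$
By Young's inequality for sequences, these pieces are summable in $X$ and
\begin{align}
\|\mathscr A_TB_m(u_1,u_2)\|_X\lesssim\|u_1\|_X\|u_2\|_X . \label{quad}
\end{align}
By (U1), (U2), the Littlewood--Paley inequality and \eqref{emb},
\begin{align}
\|\mathscr A_T(u_1u_2u_3)\|_X\lesssim
\Big(\sum_N\|P_N(u_1u_2u_3)\|^2_{L^{4/3}_{t,x}}\Big)^{1/2}
\lesssim\prod_{j=1}^3\|u_j\|_X . \label{cub}
\end{align}

Let $\mathcal N(u)$ be the right side of \eqref{sys}, and measure $u^j$ in
the space $X$ with coefficient $a_j$. Consider
$$
\mathscr Tu=1_{\{t\ge0\}}S(t)u_0-\ii\mathscr A_T\mathcal N(u).
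$$
The first term has norm $O(\|u_0\|_2)$. By \eqref{quad} and \eqref{cub},
$\mathscr T$ is a contraction on a small ball of $X$ if
$\|u_0\|_2<\delta$. The radius of the ball and $\delta$ are independent of
$T$. The fixed point is a convergent power series in $u_0$, with bounds
independent of $T$. Since $\mathscr Tu$ depends only on $u|_{[0,T]}$, this
also gives the stated uniqueness.

For $0\le t\le T$ the terms of the series are continuous in $t$ and do not
depend on $T$. So they define a solution on $[0,\infty)$. By \eqref{emb},
the series converges in $L^4([0,\infty)\times\R^2)$ and in the $V^2$ norm on
$[0,\infty)$. A function of finite $2$-variation has a limit at infinity.
Hence $u_0\mapsto S(-t)u(t)$ is analytic from a ball of $L^2$ into
$C([0,\infty],L^2)$.

This map commutes with translations. If $u_0\in H^k$, then
$z\mapsto u_0(\cdot+z)$ is a $C^k$ map into $L^2$. Composing the two maps
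gives $S(-t)u(t)\in C([0,\infty],H^k)$.

Negative times are treated by considering $\bar u(-t)$, which solves a
system of the same type. The maps $u_0\mapsto u_\pm$ have derivative equal
to the identity at zero. The inverse function theorem then gives the
scattering operator. $\hfill\Box$

\section{Proofs of Theorem \ref{sharp} and the Corollaries}\label{PF2}

{\bf Proof of Theorem \ref{sharp}.} By duality and translation in time,
\eqref{second} gives
$$
\Big|\int_I\mathcal L_m(e^{\ii\alpha_1t\Delta}f_1,e^{\ii\alpha_2t\Delta}f_2,
e^{\ii\alpha_3t\Delta}f_3)\,dt\Big|\lesssim\prod_j\|f_j\|_2
$$
for all bounded intervals $I$. Fix a point $(\xi_j)$ with $\Omega=0$ and
$W\ne0$. Take $f_j(x)=\eta e^{\ii x\cdot\xi_j}g_j(\eta x)$ with
$\hat g_j\in C_c^\infty$, and $I=[-\tau/\eta,\tau/\eta]$. Letting
$\eta\to0$, we get
$$
|m(\xi_1,\xi_2)|\,\Big|\int_{-\tau}^\tau\!\int\prod_jg_j(x-t\vv_j)\,dx\,dt\Big|
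\lesssim\prod_j\|g_j\|_2 .
$$
By density this holds for $g_j\in L^2\cap L^3$. The vectors $(1,\vv_j)$ span
a parallelepiped of volume $|W|$. Let $g_j$ be the indicator function of its
image under $(t,x)\mapsto x-t\vv_j$. This image has area $|W|$. With
$\tau=3$ we obtain $|m||W|\lesssim|W|^{3/2}$. $\hfill\Box$

\medskip
\noindent{\bf Proof of Corollary \ref{cor1}.} We apply Theorem \ref{main} to
the system for $(u,\bar u)$. By uniqueness the two components remain
conjugate. Let $\gamma=\min(b,1)$ and
$P(\xi)=\ii\xi\langle\xi\rangle^{-b}$. We have
$|P(\xi)|\le|\xi|^\theta$ for $1-\gamma\le\theta\le1$. The derivative bounds
in \eqref{null} follow from $|\nabla^kP|\lesssim|P||\xi|^{-k}$. We check the
first bound for the three types of terms.
\begin{itemize}
\item For $uu$ terms the triple is $(1,1,-1)$ and
$\Omega=-2\xi_1\cdot\xi_2$, so $|\Omega|+|W|\sim|\xi_1||\xi_2|$. If
$|\xi_1|\le|\xi_2|$, then
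$|m|\lesssim|\xi_1|^\gamma|\xi_2|^{1-\gamma}$, which is \eqref{null}.
\item For $\bar u\bar u$ terms $|\Omega|\sim\xi_{\max}^2$ and
$|m|\lesssim\xi_{\max}$.
\item For $Pu\wedge P\bar u$ the triple is $(1,-1,-1)$ and
$\Omega=2\xi_2\cdot\xi_3$. If, say, $|\xi_1|\le|\xi_2|$, then
$$
|m|\lesssim|W|^\gamma\frac{(|\xi_1||\xi_2|)^{1-\gamma}}
{\langle\xi_1\rangle^b\langle\xi_2\rangle^b}
\lesssim|W|^\gamma\xi_{\max}^{1-2\gamma}.
$$
\end{itemize}

Conversely, let the solution map be $C^2$ at zero. Rotating the phase of
the data and polarizing, we get \eqref{second} for each of the three types
separately. The symmetrized $uu$ symbol is
$$
c'+e'\cdot(P(\xi_1)+P(\xi_2))+P(\xi_1)\cdot G_1P(\xi_2).
$$
Let $\xi_1\to0$ with $\xi_1\perp\xi_2$. Theorem \ref{sharp} gives $c'=0$ and
$e'=0$. The $u\bar u$ symbol has the form
$$
c'+e'\cdot P(\xi_1)+e''\cdot P(\xi_2)+P(\xi_1)\cdot GP(\xi_2).
$$
Letting $\xi_2\to0$ with $\xi_2\perp\xi_3$ gives $c'=0$ and $e'=0$. Letting
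$\xi_3\to0$ instead gives $e''\cdot P(\xi)=P(\xi)\cdot GP(\xi)$ for all
$\xi$. By parity, $e''=0$ and $G$ is antisymmetric.

Finally, the $\bar u\bar u$ terms in \eqref{good} satisfy \eqref{second} by
\eqref{quad}. So the remaining term $c'\bar u^2$ satisfies it too. Under
$f_j\mapsto\eta f_j(\eta\,\cdot)$ the left side of \eqref{second} for this
term is multiplied by $1/\eta$. Hence $c'=0$. $\hfill\Box$

\medskip
\noindent{\bf Proof of Corollary \ref{cor2}.} The function $|\nabla|u$ solves
\eqref{sys} with the symbols
$$
m=-\frac{|\xi_3|}{|\xi_1||\xi_2|}\,\xi_1\cdot G\xi_2 .
$$
They are $O(\xi_{\max})$ and satisfy the derivative bounds in
\eqref{null}. If $\kappa>0$, the quadratic form $\Omega$ is definite, so
$|\Omega|\sim\xi_{\max}^2$. By \eqref{Om} and the hypothesis, the same holds
for $\kappa<0$ when $\xi_{\min}\ll\xi_{\max}$. If $\kappa<0$,
$\xi_{\min}\sim\xi_{\max}$ and $G$ is antisymmetric, then
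$|m|\lesssim|W|/\xi_{\max}$. Thus \eqref{null} holds with $\gamma=1$.

Conversely, let $\kappa<0$. For $\xi_2=s\xi_1$ we have
$$
\Omega=\big(\alpha_1+\alpha_3+2\alpha_3s+(\alpha_2+\alpha_3)s^2\big)|\xi_1|^2 .
$$
This polynomial has discriminant $-4\kappa>0$. So it has a simple real
root, and by the hypothesis this root is neither $0$ nor $-1$. By the
implicit function theorem, the corresponding points are limits of
resonances with $W\ne0$. If \eqref{second} holds, Theorem \ref{sharp} gives
$\xi_1\cdot G\xi_1=0$ for all $\xi_1$. Hence $G$ is antisymmetric.
$\hfill\Box$

\appendix
\section{Appendix}

The following is a case of the nonlinear Loomis--Whitney inequality of
Bennett, Carbery and Wright \cite{BCW} and Bejenaru, Herr and Tataru
\cite{BHT}. We need the exact dependence on $\varphi$ without any angular
localization, so we give a direct proof.

\begin{prop}\label{LW}
Let $\kappa\ne0$ and
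$\Gamma=\{\xi_{\max}\sim1,\ |\xi_1\wedge\xi_2|\sim\varphi\}$. For all
$\tau\in\R$ and $f_j\ge0$,
$$
\iint_\Gamma\delta(\Omega-\tau)f_1(\xi_1)f_2(\xi_2)f_3(\xi_3)\,d\xi_1d\xi_2
\lesssim\varphi^{-1/2}\prod_{j=1}^3\|f_j\|_2 .
$$
\end{prop}
{\bf Proof.} By symmetry we may assume $r=|\xi_3|\sim1$. In the frame where
$\xi_3=(r,0)$, write $\xi_1=(x,y)$ and $\xi_2=(-r-x,-y)$. Then
$|y|\sim\varphi$. After splitting $\Gamma$ into $O(1)$ parts, we may assume
that $(r,x,y/\varphi)$ lies in a small box.

Put $s_j=|\xi_j|^2$, $\theta=\arg\xi_3$ and
$\vartheta_j=\arg\xi_j-\theta$. On the plane $\sum\alpha_js_j=\tau$ we regard
$\vartheta_1$ as a function of $(s_1,s_3)$, and $\vartheta_2$ as a function
of $(s_2,s_3)$. We have
$\sqrt{s_1}\cos\vartheta_1=x=(s_2-s_1-s_3)/(2r)$, and a symmetric formula for
$\vartheta_2$. Differentiating, we get
$$
\partial_{s_3}\vartheta_1=\frac{1+\alpha_3/\alpha_2+x/r}{2ry},\qquad
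\partial_{s_3}\vartheta_2=\frac{-\alpha_3/\alpha_1+x/r}{2ry}.
$$
At the same point their difference is $\kappa/(2\alpha_1\alpha_2ry)$. As the
box is small,
\begin{align}
|\partial_{s_3}\vartheta_1(s_1,s_3)-\partial_{s_3}\vartheta_2(s_2',s_3)|
\gtrsim\varphi^{-1} \label{jac}
\end{align}
for any two triples $(\xi_1,\xi_2,\xi_3)$ and $(\xi_1',\xi_2',\xi_3)$ in
$\Gamma\cap\{\Omega=\tau\}$.

For fixed $\xi_3$ we have
$\delta(\Omega-\tau)\,d\xi_1\sim\varphi^{-1}ds_1$. Also
$d\xi_3=\frac12ds_3\,d\theta$. So it suffices to show that
$$
\iint\Big(\int f_1(\xi_1)f_2(\xi_2)\,ds_1\Big)^2ds_3\,d\theta\lesssim
\varphi\,\|f_1\|_2^2\|f_2\|_2^2,
$$
where all integrals are restricted to $\Gamma$. We expand the square and use
$$
2f_1(\xi_1)f_2(\xi_2)f_1(\xi_1')f_2(\xi_2')\le
f_1(\xi_1)^2f_2(\xi_2')^2+f_1(\xi_1')^2f_2(\xi_2)^2 .
$$
Since $ds_1'\sim ds_2'$, the left side is bounded by a constant times
$$
\int f_1(\xi_1)^2f_2(\xi_2')^2\,ds_3\,d\theta\,ds_1\,ds_2' .
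$$
For fixed $s_1,s_2'$ we change variables from $(s_3,\theta)$ to
$$
(\arg\xi_1,\arg\xi_2')=
(\theta+\vartheta_1(s_1,s_3),\ \theta+\vartheta_2(s_2',s_3)).
$$
By \eqref{jac} the Jacobian is $\gtrsim\varphi^{-1}$. The admissible values
of $s_3$ form a semialgebraic set of bounded complexity, hence a union of
$O(1)$ intervals. On each of them $\vartheta_1-\vartheta_2$ is strictly
monotone and bounded by $2\pi$. So the change of variables has bounded
multiplicity, and the estimate follows. $\hfill\Box$

\end{document}
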